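\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}

\title{\bf Toeplitz operators with bounded symbols on Bergman and Fock spaces need not have invariant subspaces}
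\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the invariant subspace problem for Toeplitz operators with bounded symbols on Bergman and Fock spaces. Recent counterexamples show that the Berezin transform does not locate the essential spectrum of such an operator. The more basic question is whether these operators always have some spectral structure, in the weakest sense of a nontrivial closed invariant subspace.

We prove that they do not. In every dimension $d\ge1$, both the Bergman space $A^2(\mathbb B_d)$ and the Fock space $F^2(\mathbb C^d)$ carry a Toeplitz operator whose only closed invariant subspaces are $\{0\}$ and the whole space. Its symbol is bounded and is Lipschitz for the Bergman metric or the Euclidean metric, respectively. Such operators are strongly dense among all Toeplitz operators with bounded symbols. As a consequence, there is a pseudodifferential operator of class $S^0_{0,0}$ on $L^2(\mathbb R^d)$ with no nontrivial closed invariant subspace. The proof combines the doubling idea from the recent negative solution of the invariant subspace problem with two properties of Toeplitz operators. Slowly varying symbols create a Fredholm index, which allows eigenvalues to be moved, and the matrix entries of high degree produced by a compactly supported symbol can be cancelled exactly by a very small change of the symbol.
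\end{abstract}

\vspace{0.5em}
{\footnotesize\noindent\textit{2020 Mathematics Subject Classification.} 47B35, 47A15 (primary); 30H20, 32A36, 47A53, 47G30 (secondary).}

\section{Introduction}

Per\"al\"a and Virtanen \cite{PV} proposed a test, in terms of the Berezin transform $\widetilde f$, for the essential spectrum of a Toeplitz operator $T_f$ to lie in $[0,\infty)$. Fulsche \cite{Fulsche} showed that the test fails for general symbols on the Fock space, and Looi \cite{Looi} showed that it fails for radial symbols on the Bergman and Fock spaces in every dimension. These papers belong to a long effort to find out how much spectral theory an operator inherits from being Toeplitz with a bounded symbol. The operators in them are self-adjoint, so they have a spectral decomposition, and the difficulty lies in reading it from the symbol. For complex symbols one must first ask whether there is any decomposition at all.

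\begin{question}\label{q:main}
Let $H$ be $A^2(\mathbb B_d)$ or $F^2(\C^d)$, and let $f$ be bounded. Must $T_f:H\to H$ have a closed invariant subspace other than $\{0\}$ and $H$?
\end{question}

The answer is yes for real, radial, holomorphic and antiholomorphic symbols. It is also yes if $\widetilde f$ tends to a constant at the boundary (at infinity, for the Fock space), because $T_f$ is then a compact perturbation of a scalar \cite{AxlerZheng,Englis}. On the Hardy space the corresponding question is classical; sufficient conditions were given by Peller \cite{Peller}, and see \cite{MullerTomilov} for a recent criterion with applications to Toeplitz operators. To our knowledge, Question~\ref{q:main} has remained open on each of the spaces in its statement, including $A^2(\D)$ and $F^2(\C)$.

We answer it in the negative on all of them. Theorem~\ref{thm:main} gives, for every $d\ge1$ and for both families of spaces, a bounded symbol $f$ such that
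\[
\overline{\operatorname{span}}\{h,\,T_fh,\,T_f^2h,\dots\}=H
\qquad\text{for every nonzero } h\in H.
\]
The symbol is Lipschitz for the natural metric of the domain, so it belongs to the bounded uniformly continuous class used in \cite{Fulsche}. It can be prescribed on any compact set up to an arbitrarily small error. Through the Bargmann transform we also obtain a Weyl pseudodifferential operator without nontrivial invariant subspaces, whose symbol is bounded together with all its derivatives.

The closest earlier work is the recent negative solution of the invariant subspace problem on Hilbert space \cite{ISP}, for which we follow the accounts of Tao \cite{Tao} and Badea \cite{Badea}. That operator is a norm limit of infinite amplifications of nilpotent matrices, on a space built for the purpose. Versions of it have since been realized as multiplication by $z$ on a specially constructed completion of the polynomials \cite{BadeaOLoughlin}, and used to produce infinite-dimensional gaps in the invariant subspace lattice of the Bergman shift \cite{ChenChengFangHou}. These results do not decide Question~\ref{q:main}. The construction in \cite{ISP} rests on exact identities between finite matrices, while a nonzero Toeplitz operator on $A^2(\D)$ with bounded symbol never has finite rank \cite{Luecking}. Toeplitz operators are norm dense in the Toeplitz algebra \cite{Xia}, but this does not help directly: the absence of invariant subspaces is not an open condition, and a small operator may require a large symbol.

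Our symbol is a locally uniform limit of compactly supported symbols. At each stage we take a new pair of unit vectors $a,b$ and arrange that no invariant subspace contains a vector near $a$ while being orthogonal to a vector near $b$. This is done in three moves. First we add a reflected copy of the symbol far away. The eigenvectors split into even and odd ones, and this yields an invariant subspace $X$ that is not orthogonal to $b$, and a subspace $Y\perp X$, invariant under the adjoint, that is not orthogonal to $a$. Next we add slowly varying symbols that wind around the relevant eigenvalues. Their Fredholm index allows us to replace $X$ and $Y$ by subspaces belonging to a single eigenvalue. Finally, a small perturbation turns that eigenvalue into one Jordan block, in which every vector that is not orthogonal to $Y$ generates all of $X$.

The second move requires certain matrix entries to vanish exactly. For this we use the radial moment integrals that also drive the examples in \cite{Looi}. An entry of degree $m$ weighs the symbol against $r^{2m}$. What a symbol supported in $r\le r_0$ contributes to it can therefore be cancelled by an exponentially smaller symbol supported a little further out.

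Several ideas are taken from elsewhere. Spreading a vector over two copies of a block, letting polynomials act independently on the copies, averaging over the copies to preserve a lower bound for matrix coefficients, and creating that lower bound with a single Jordan block all come from \cite{ISP}; see \cite[Section 2]{Badea}. The quantity \eqref{eq:R} is a penalized form of what Tao \cite{Tao} calls reach. Absorbing eigenvalues into a region of nonzero index is a standard device in approximation theory for operators \cite{CowenDouglas,Herrero}. Here it replaces the nilpotent algebra of \cite{ISP}, and it is carried out, together with the doubling, inside the class of Toeplitz operators and with a fixed bound on the symbol. No theorem from \cite{ISP,Tao,Badea} is used in the proofs.

Section~\ref{sec:spaces} develops the tools for changing a Toeplitz operator in a prescribed way. Section~\ref{sec:example} constructs the counterexample. The two families of spaces and all dimensions are treated together.

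\section{Bergman and Fock spaces}\label{sec:spaces}

\subsection{Toeplitz operators and their eigenvalues}

Let $\cD=\cD_d$ be the unit ball $\mathbb B_d$ or $\C^d$, with the probability measure
\[
d\nu_d=\frac{d!}{\pi^d}\,dV
\qquad\text{or}\qquad
d\nu_d=\frac1{\pi^d}e^{-|z|^2}\,dV,
\]
respectively. Let $H$ be the space of holomorphic functions in $L^2(\nu_d)$, let $P$ be the orthogonal projection onto $H$, and put $T_fh=P(fh)$. Then $\|T_f\|\le\|f\|_\infty$ and $T_f^*=T_{\bar f}$, and $T_f$ is compact when $f$ is bounded and has compact support. If $f_k\to f$ boundedly and almost everywhere, then $T_{f_k}\to T_f$ $*$-strongly, that is, both the operators and their adjoints converge strongly. We write $P_X$ for the orthogonal projection onto a subspace $X$. In operator identities, $o(1)$ refers to the operator norm.

If $A$ is compact and $B_k\to0$ $*$-strongly, then
\begin{equation}\label{eq:orth}
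\|AB_k\|+\|B_kA\|\to0,
\qquad
\limsup_k\|A+B_k\|\le\max\big\{\|A\|,\ \limsup_k\|B_k\|\big\}.
\end{equation}
To see this, approximate $A$ by $\Pi A\Pi$ with $\Pi$ an orthogonal projection of finite rank, and note that $B_k=(I-\Pi)B_k(I-\Pi)+o(1)$.

For $\eta\in\cD$ let $K_\eta$ be the reproducing kernel and $k_\eta=K_\eta/\|K_\eta\|$. Let $\varphi_\eta$ be the standard involutive automorphism of $\mathbb B_d$ exchanging $0$ and $\eta$, or $\varphi_\eta(z)=\eta-z$ on $\C^d$. The operator $U_\eta h=(h\circ\varphi_\eta)k_\eta$ is a self-adjoint unitary, and
\[
U_\eta T_fU_\eta=T_{f\circ\varphi_\eta}.
\]
As $\eta$ leaves every compact subset of $\cD$, the operators $U_\eta$ tend weakly to $0$, since $|\langle U_\eta k_z,k_{z'}\rangle|=|\langle k_{\varphi_\eta(z)},k_{z'}\rangle|\to0$.

Let $\beta(z,\eta)$ be the Bergman distance $\operatorname{artanh}|\varphi_\eta(z)|$ on $\mathbb B_d$, or $|z-\eta|$ on $\C^d$. It is a Riemannian distance for which every $\varphi_\eta$ is an isometry. The projection $z\mapsto z_1$ from $\cD_d$ to $\cD_1$ does not increase it. We write $\Lip(f)$ for the Lipschitz constant with respect to $\beta$, and set
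\[
\cC=C_c^1(\cD),\qquad \|f\|_*=\|f\|_\infty+\Lip(f).
\]
For a $C^1$ function, $\Lip(f)$ is the supremum of the norm of its differential. Thus $\Lip(f+g)=\max\{\Lip(f),\Lip(g)\}$ if $f,g\in\cC$ have disjoint supports. On functions supported in a fixed compact set, $\|\cdot\|_*$ is dominated by the usual $C^1$ norm.

The following estimate is well known; compare \cite{BBCZ}.

\begin{lemma}\label{lem:product}
If $g$ is bounded and $u$ is bounded and Lipschitz, then
\[
\|T_{gu}-T_gT_u\|\le C\|g\|_\infty\Lip(u),
\]
where $C$ depends only on $H$.
\end{lemma}

\begin{proof}
We have $(T_{gu}-T_gT_u)h=P\big(g\,(I-P)(uh)\big)$ and
\[
|(I-P)(uh)(z)|\le\Lip(u)\int_{\cD}\beta(z,\eta)|K_\eta(z)|\,|h(\eta)|\,d\nu_d(\eta).
\]
It suffices to show that the last integral operator is bounded on $L^2(\nu_d)$. On $\C^d$ it is unitarily equivalent to convolution with $\pi^{-d}|z|e^{-|z|^2/2}$. On the ball, the bound $\beta(z,\eta)\le C(1-|\varphi_\eta(z)|^2)^{-1/4}$ shows that its kernel is at most
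\[
C(1-|z|^2)^{-1/4}(1-|\eta|^2)^{-1/4}|1-\langle z,\eta\rangle|^{-d-1/2}.
\]
Schur's test with $(1-|z|^2)^{-1/2}$ applies, by \cite[Proposition 1.4.10]{Rudin}.
\end{proof}

\begin{lemma}\label{lem:forms}
Let $(x_i)$ and $(y_j)$ be two finite linearly independent families in $H$. Every matrix of the corresponding size has the form $(\langle T_gx_i,y_j\rangle)$ with $g\in\cC$.
\end{lemma}

\begin{proof}
Otherwise there are numbers $c_{ij}$, not all zero, such that $\sum c_{ij}x_i\overline{y_j}$ integrates to zero against every $g\in\cC$, and hence vanishes. The function $\sum c_{ij}x_i(z)\overline{y_j(\eta)}$ is holomorphic in $(z,\bar\eta)$ and vanishes for $z=\eta$, so it vanishes identically. This contradicts linear independence.
\end{proof}

It follows that finitely many nonzero eigenvalues, with their Jordan structure, can be perturbed freely.

\begin{lemma}\label{lem:riesz}
Let $f\in\cC$, and let $E$ be the Riesz projection of $T_f$ for a finite set $\Lambda$ of nonzero eigenvalues. For every operator $Z$ on $\ran E$ sufficiently close to $T_f|_{\ran E}$ there are $g\in\cC$ and an invertible operator $W$ on $H$ such that
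\[
T_{f+g}Wx=WZx\qquad(x\in\ran E),
\]
and $WEW^{-1}$ is the Riesz projection of $T_{f+g}$ for the part of its spectrum near $\Lambda$. Moreover $\|g\|_*\to0$ and $\|W-I\|\to0$ as $Z\to T_f|_{\ran E}$. If $f\circ\varphi_\eta=f$ and $Z$ commutes with $U_\eta|_{\ran E}$, we may take $g\circ\varphi_\eta=g$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:forms} there is a finite-dimensional space $\mathcal V\subset\cC$ that $g\mapsto ET_gE$ maps bijectively onto the operators on $\ran E$. For small $g\in\mathcal V$ let $E_g$ be the Riesz projection of $T_{f+g}$ defined by a fixed contour around $\Lambda$, and put
\[
W_g=E_gE+(I-E_g)(I-E),\qquad Z(g)=EW_g^{-1}T_{f+g}W_gE.
\]
These depend holomorphically on $g$. Since $W_0=I$ and $W_gE=E_gW_g$, we have $T_{f+g}W_g=W_gZ(g)$ on $\ran E$. Let a dot denote the derivative at $0$ in the direction $g$. Differentiating $E_g^2=E_g$ gives $E\dot EE=0$, and hence $E\dot WE=0$. Therefore
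\[
\dot Z=ET_gE+[T_f,E\dot WE]=ET_gE,
\]
and the inverse function theorem applies.

In the symmetric case $E$ commutes with $U_\eta$. Replacing $g$ by $(g+g\circ\varphi_\eta)/2$ shows that $g\mapsto ET_gE$ maps the symmetric symbols onto the operators on $\ran E$ commuting with $U_\eta$. For symmetric $g$ the operator $Z(g)$ commutes with $U_\eta$, so the same argument works within these two spaces.
\end{proof}

\subsection{Radial moments and matrix entries}

Write $z=(z_1,z')$ and $\zeta=z_1/|z_1|$. Put $r_\infty=1$ and $\tau(r)=\sqrt{1-r^2}$ for the ball, and $r_\infty=\infty$ and $\tau(r)=1$ for $\C^d$. The substitution $z'=\tau(|z_1|)\xi$ identifies $\cD_d$ diffeomorphically with $\cD_1\times\cD_{d-1}$, and $\nu_d$ becomes the product of a radial measure in $z_1$ and $\nu_{d-1}(d\xi)$. When $d=1$, the variables $z',\xi$ and the multi-indices $\mu,\gamma$ below are absent, and integrals over $\cD_{d-1}$ are omitted.

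For a bounded symbol $h$ define its \emph{entries} by
\[
[h]_{j\mu,k\gamma}=\langle T_h(z_1^jz'^\mu),z_1^kz'^\gamma\rangle .
\]
For $h=\phi(|z_1|)\zeta^l\omega(\xi)$, polar coordinates give
\begin{equation}\label{eq:entry}
[h]_{j\mu,k\gamma}
=\delta_{j+l,k}\int_0^{r_\infty}\phi(r)r^{j+k}\rho_{\mu\gamma}(r)\,dr
\int_{\cD_{d-1}}\omega(\xi)\xi^\mu\bar\xi^\gamma\,d\nu_{d-1}(\xi),
\end{equation}
where $\rho_{\mu\gamma}(r)=2d\,r(1-r^2)^{d-1+(|\mu|+|\gamma|)/2}$ for the ball and $\rho_{\mu\gamma}(r)=2re^{-r^2}$ for $\C^d$.

Given an integer $n\ge0$, let
\[
G=\overline{\operatorname{span}}\{z_1^jz'^\mu:\ j\ge0,\ |\mu|\le n\},
\qquad
G_m=\operatorname{span}\{z_1^jz'^\mu:\ j\le m,\ |\mu|\le n\},
\]
and let $P_m=P_{G_m}$. Thus $G=H$ when $d=1$. A bounded symbol $h$ is \emph{$B$-banded} if $G$ reduces $T_h$ and $[h]_{j\mu,k\gamma}=0$ whenever $|j-k|>B$ and $|\mu|,|\gamma|\le n$. It is \emph{banded} if this holds for some $B$. For $|\mu|,|\gamma|\le n$ and $0<r<r_\infty$ we have
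\begin{equation}\label{eq:decay}
\|z_1^jz'^\mu\|\ge c_r\,r^j,
\qquad
|[h]_{j\mu,k\gamma}|\le C\|h\|_\infty r^{j+k}
\quad\text{if $h=0$ for $|z_1|>r$},
\end{equation}
with $c_r>0$ and $C$ independent of $j,k,h$.

\begin{lemma}\label{lem:entries}
Fix $n$ and integers $m_0,B\ge0$.
\begin{enumerate}
\item[(a)] There is a linear map $\Gamma$ from the $B$-banded symbols into a finite-dimensional space of $B$-banded symbols in $\cC$ such that $T_{h-\Gamma h}$ and its adjoint vanish on $G_{m_0}$, and
\[
\|\Gamma h\|_*\le C\|P_{m_0+B}T_hP_{m_0+B}\|.
\]
In particular, $\|\Gamma h_k\|_*\to0$ if $h_k\to0$ boundedly and pointwise.
\item[(b)] Let $h$ be $B$-banded and vanish for $|z_1|>r_0$, where $r_0<r_\infty$, and let $L\ge0$. For large $m$ there are $B$-banded $g_m\in\cC$, with $\|g_m\|_*\to0$, such that $T_{g_m}$ and its adjoint vanish on $G_{m_0}$ and
\[
[h-g_m]_{j\mu,k\gamma}=0\qquad(m\le j,k\le m+L,\ \ |\mu|,|\gamma|\le n).
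\]
\item[(c)] Let $F=P_{m_0}FP_{m_0}$ be an operator, and let $x,y\in G$. There are banded $g\in\cC$ such that $T_g=F$ and $T_g^*=F^*$ on $G_{m_0}$, with $\langle T_gx,y\rangle$ arbitrarily close to $\langle Fx,y\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|\mu|,|\gamma|\le n$ there is $\omega_{\mu\gamma}\in C_c^1(\cD_{d-1})$ with
\begin{equation}\label{eq:omega}
\int\omega_{\mu\gamma}\,\xi^{\mu'}\bar\xi^{\gamma'}\,d\nu_{d-1}=\delta_{\mu\mu'}\delta_{\gamma\gamma'}
\qquad\text{whenever }\min\{|\mu'|,|\gamma'|\}\le n.
\end{equation}
Indeed, Lemma~\ref{lem:forms} gives this for $|\mu'|,|\gamma'|\le2n$. Taking the Fourier component of frequency $|\gamma|-|\mu|$ under $\xi\mapsto e^{it}\xi$ preserves these conditions and gives the remaining ones. For $d=1$ put $\omega_{\mu\gamma}=1$.

Given $L$ and $0<r_1<r_2<r_\infty$, choose $\theta_0,\dots,\theta_{2L}\in C_c^\infty(r_1,r_2)$ with
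\begin{equation}\label{eq:theta}
\int\theta_s(r)r^{s'}\,dr=\delta_{ss'}\qquad(0\le s,s'\le2L).
\end{equation}
To an array $(c_{j\mu,k\gamma})$ indexed by $m\le j,k\le m+L$ and $|\mu|,|\gamma|\le n$ associate
\begin{equation}\label{eq:corrector}
g=\sum c_{j\mu,k\gamma}\,
\frac{\theta_{j+k-2m}(|z_1|)}{|z_1|^{2m}\rho_{\mu\gamma}(|z_1|)}\,
\zeta^{k-j}\,\omega_{\mu\gamma}(\xi)\in\cC .
\end{equation}
Extend the array by zero. By \eqref{eq:entry}, \eqref{eq:omega} and \eqref{eq:theta}, the space $G$ reduces $T_g$, and on $G$ we have
\begin{equation}\label{eq:match}
[g]_{j\mu,k\gamma}=c_{j\mu,k\gamma}\qquad\text{whenever }2m\le j+k\le2m+2L.
\end{equation}
If the array vanishes for $|j-k|>B$, then $g$ is $B$-banded. Also
\begin{equation}\label{eq:cost}
\|g\|_*\le C(m+1)r_1^{-2m}\max|c_{j\mu,k\gamma}|,
\end{equation}
with $C$ independent of $m$.

(a) Take $m=0$, $L=m_0+B$, and the array of entries of $h$.

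(b) Enlarge $r_0$ so that all symbols in the range of $\Gamma$ also vanish for $|z_1|>r_0$, and take $r_1>r_0$. For a $B$-banded symbol $h'$ vanishing for $|z_1|>r_0$, let $\Theta_mh'$ be the symbol \eqref{eq:corrector} formed from the entries of $h'$. By \eqref{eq:decay} and \eqref{eq:cost},
\[
\|\Theta_mh'\|_*\le C(m+1)(r_0/r_1)^{2m}\|h'\|_\infty .
\]
Hence, for large $m$, the equation $e=\Gamma\Theta_m(h+e)$ has a solution $e_m\in\ran\Gamma$, given by a Neumann series, and $\|e_m\|_*\to0$. Put $g_m=\Theta_m(h+e_m)-e_m$. The two required properties follow from
\[
g_m=(I-\Gamma)\Theta_m(h+e_m),\qquad h-g_m=(I-\Theta_m)(h+e_m).
\]

(c) Take $m=0$, $L=2m_0$, and the array $\langle F(z_1^jz'^\mu),z_1^kz'^\gamma\rangle$. Choose the $\theta_s$ with support in $(0,1)$, and use $\eps^{-s-1}\theta_s(r/\eps)$ in place of $\theta_s$ in \eqref{eq:corrector}, where $0<\eps<1/4$. These functions still satisfy \eqref{eq:theta}. The resulting symbol is $m_0$-banded, and \eqref{eq:match} gives $T_g=F$ and $T_g^*=F^*$ on $G_{m_0}$. Its entries with $j+k>2L$ are bounded by $C\eps^{j+k-2L}$. By \eqref{eq:decay}, the coefficients of $z_1^jz'^\mu$ in $x$ and $y$ are $O(2^j)$. Thus
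\[
|\langle T_gx,y\rangle-\langle Fx,y\rangle|\le C\sum_{s>2L}(s+1)2^s\eps^{s-2L}\longrightarrow0
\qquad(\eps\to0).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cut}
Let $f\in\cC$, $\eps>0$ and $N\ge1$. There are $n,m\ge N$ and a banded $f'\in\cC$ such that $\|f'-f\|_*<\eps$ and $G_m$ reduces $T_{f'}$.
\end{lemma}

\begin{proof}
By polynomial approximation in $C^1$, we may assume that $f=\chi_1(|z_1|)\chi_2(|\xi|)Q$, where $\chi_1,\chi_2$ are smooth cutoffs and $Q$ is a polynomial of some degree $B$ in $z_1,\bar z_1,\xi,\bar\xi$. If $d=1$, this symbol is $B$-banded.

Let $d\ge2$, and let $\rho(r)\,dr$ be the distribution of $|\xi|$ under $\nu_{d-1}$. A term of $Q$ containing $\xi^{\mu'}\bar\xi^{\gamma'}$ contributes to $[f]_{j\mu,k\gamma}$ only if $|\mu|+|\mu'|=|\gamma|+|\gamma'|$. If $t$ is this common value, the contribution is a multiple of $\int\chi_2(r)r^{2t}\rho(r)\,dr$. When exactly one of $|\mu|,|\gamma|$ is at most $n$, we have $n<t\le n+B$. Suppose that $\chi_2$ is supported in $[0,r_0]$, and take $\theta_s$ as in \eqref{eq:theta}, with $L=B$ and $r_1>r_0$. Subtracting
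\[
\frac1{r^{2n}\rho(r)}\sum_{s=0}^{2B}\theta_s(r)\int\chi_2(r')\,r'^{\,2n+s}\rho(r')\,dr'
\]
from $\chi_2$ makes all these moments vanish, so that $f$ becomes $B$-banded. This changes $f$ by $O(n(r_0/r_1)^{2n})$ in $\|\cdot\|_*$, which is small for large $n$.

Now apply Lemma~\ref{lem:entries}(b) with $L=2B$. An entry of $f-g_m$ with exactly one of $j,k$ at most $m+B$ lies either outside the band or in the cleared square. Hence $G_{m+B}$ reduces $T_{f-g_m}$.
\end{proof}

\begin{lemma}\label{lem:exhaust}
For $f\in\cC$ there are $f_i\in\cC$ with $\|f_i-f\|_*\to0$, and Riesz projections $E_i$ of $T_{f_i}$ for finite sets of nonzero eigenvalues, such that $E_i\to I$ $*$-strongly.
\end{lemma}

\begin{proof}
Take $f'$ and $G_m$ from Lemma~\ref{lem:cut}. The space $G_m$ contains all polynomials of degree at most $N$. It therefore suffices to find an arbitrarily small perturbation of $f'$ with such a Riesz projection arbitrarily close to $P_m$ in norm.

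A nonzero, nonnegative radial symbol in $\cC$ acts diagonally on monomials, with positive eigenvalues. Adding a suitable small multiple of it, we may assume that $T_{f'}|_{G_m}$ is invertible. Let $\Lambda$ be the spectrum of this restriction, and let $E$ be the Riesz projection of $T_{f'}$ for $\Lambda$. Then $EP_m=P_mE=P_m$. Apply Lemma~\ref{lem:riesz} with $Z=(T_{f'}+sP_m)|_{\ran E}$ and small $s\ne0$. The Riesz projection of the perturbed operator for $\Lambda+s$ is $WP_mW^{-1}$, which tends to $P_m$ as $s\to0$.
\end{proof}

\section{A counterexample on the Bergman and Fock spaces}\label{sec:example}

\begin{theorem}\label{thm:main}
Let $d\ge1$, and let $H$ be $A^2(\mathbb B_d)$ or $F^2(\C^d)$. There is a bounded Lipschitz symbol $f$ such that the only closed invariant subspaces of $T_f$ are $\{0\}$ and $H$.

More precisely, let $f_0\in C_c^1(\cD)$ satisfy $\|f_0\|_\infty<1$ and $\Lip(f_0)<L_0$. Then $f$ can be chosen with $\|f\|_\infty\le1$ and $\Lip(f)\le L_0$, and with $|f-f_0|$ arbitrarily small on any given compact subset of $\cD$.
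\end{theorem}

We first describe the conditions that are carried through the induction. The inductive step then consists of Propositions~\ref{prop:double}, \ref{prop:move} and~\ref{prop:link}.

\subsection{Admissible symbols}

Fix $L_0>0$. Let $\mathcal X$ be the set of continuous functions on $\cD$ bounded by $1$, with a complete metric for locally uniform convergence. Neighborhoods of symbols are always taken in $\mathcal X$.

For unit vectors $a,b$ and a finite set $\mathcal A$ of operators containing $0$, put
\begin{equation}\label{eq:R}
R(\mathcal A;a,b)=\inf_{v,w\in H}\Big(\max_{A\in\mathcal A}\Re\langle Av,w\rangle+\|v-a\|^2+\|w-b\|^2\Big).
\end{equation}
Taking $v=0$ and $w=b$ shows that $R\le1$, so the infimum may be restricted to $\|v\|,\|w\|\le2$. In particular, $R$ depends continuously on the operators in $\mathcal A$ in the operator norm.

A \emph{scheme} consists of the following data.
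\begin{itemize}
\item A finite set $\cB$ of pairs $(q,M)$, where $q$ is a polynomial with $q(0)=0$ and $M\ge1$. It contains the pair with $q(\lambda)=\lambda$ and $M=1$.
\item A finite, possibly empty, list of \emph{links} $(a_j,b_j,M_j,\cQ_j)$. Here $a_j,b_j$ are unit vectors, $\cQ_j$ is a finite set of polynomials containing $0$, and $(q,M_j)\in\cB$ for all $q\in\cQ_j$.
\end{itemize}
A \emph{refinement} of a scheme may enlarge $\cB$, replace the sets $\cQ_j$, and append links. It keeps the existing triples $(a_j,b_j,M_j)$.

Let $\Omega\subset\D$ be the component containing $0$ of
\[
\{\lambda\in\C:\ |q(\lambda)|<1\text{ for all }(q,M)\in\cB\}.
\]
By the maximum principle, $\Omega$ contains the polynomial hull of each of its compact subsets, and so it is simply connected. A symbol $f\in\cC$ is \emph{admissible} for the scheme if
\begin{enumerate}
\item[(A1)] $\|f\|_\infty<1$, $\Lip(f)<L_0$, and $\sigma(T_f)\subset\Omega$;
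\item[(A2)] $\|q(T_f)\|<M$ for all $(q,M)\in\cB$;
\item[(A3)] $R\big(\{q(T_f):q\in\cQ_j\};a_j,b_j\big)>1/5$ for every link.
\end{enumerate}
The admissible symbols form an open subset of $(\cC,\|\cdot\|_*)$. The definition is symmetric under taking adjoints: $f$ is admissible if and only if $\bar f$ is admissible for the scheme obtained by conjugating the coefficients of all polynomials and exchanging $a_j$ with $b_j$.

The next lemma allows links to be given by holomorphic functions.

\begin{lemma}\label{lem:mergelyan}
Suppose that $f\in\cC$ satisfies \textup{(A1)} and \textup{(A2)}. Consider the triples $(a_j,b_j,M_j)$ of the scheme, possibly followed by a new triple with $M_j\ge1$. For each $j$, let $\Phi_j\ni0$ be a finite set of functions holomorphic near $\sigma(T_f)$ such that
\[
\phi(0)=0,\qquad \max_{\sigma(T_f)}|\phi|<1,\qquad \|\phi(T_f)\|<M_j\qquad(\phi\in\Phi_j),
\]
and $R(\{\phi(T_f):\phi\in\Phi_j\};a_j,b_j)>1/5$. Then $f$ is admissible for a refinement whose links have these triples.
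\end{lemma}

\begin{proof}
Since $T_f$ is compact, its spectrum lies in the interiors of finitely many disjoint closed discs in $\Omega$, near which all the functions $\phi$ are holomorphic and have modulus less than $1$. Join the discs one at a time by polygonal arcs in $\Omega$. Choose each arc so that it meets the discs and the earlier arcs only at its endpoints, one on the part already joined and the other on a new disc. The union $\Sigma$ is compact and connected, its complement is connected, and its interior is the union of the open discs.

Extend each $\phi$ continuously from the discs to $\Sigma$, keeping its modulus less than $1$. By Mergelyan's theorem the extension is a uniform limit on $\Sigma$ of polynomials $q$, and we may take $q(0)=0$. The Cauchy integral formula gives $q(T_f)\to\phi(T_f)$ in norm. Let $\cQ_j$ consist of $0$ and sufficiently good approximants of the functions in $\Phi_j$, and add the pairs $(q,M_j)$ to $\cB$. Then (A2) and (A3) hold. All the old and new polynomials have modulus less than $1$ on $\Sigma$, so $\sigma(T_f)\subset\Sigma$ lies in the new domain $\Omega$.
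\end{proof}

Admissibility also survives the addition of certain symbols that are not small. Let $\psi$ be a polynomial with $\psi(\overline\D)\subset\Omega$, and let $c\in\D$ satisfy $\psi(c)=0$. Call $u\in C^1(\cD)$ \emph{$\delta$-slow} if
\[
|u|\le1,\qquad \Lip(u)<\delta,\qquad u(z)=c\quad\text{for }\beta(0,z)\le1/\delta .
\]

\begin{lemma}\label{lem:slow}
Let $f$ be admissible, and let $\cU$ be a neighborhood of $f$. There is $\delta>0$ with the following property. If $u$ is $\delta$-slow, $u-c$ has compact support, and $g\in\cC$ satisfies $\|g\|_*<\delta$, then $f+\psi\circ u+g$ is admissible and belongs to $\cU$.
\end{lemma}

\begin{proof}
Take any such $u_k,g_k$ with $\delta_k\to0$, and put $f_k=f+\psi\circ u_k+g_k$. It suffices to verify the conclusion for large $k$. Clearly $f_k\to f$ locally uniformly. The supports of $f$ and $\psi\circ u_k$ are eventually disjoint, the set $\Sigma=\psi(\overline\D)$ is a compact subset of $\D$, and $\Lip(\psi\circ u_k)\to0$. Hence the two bounds on the symbol in (A1) eventually hold.

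Let $q$ be any polynomial with $q(0)=0$. Since $T_{\psi\circ u_k}\to0$ $*$-strongly, \eqref{eq:orth} and Lemma~\ref{lem:product} give
\begin{equation}\label{eq:split}
q(T_{f_k})=q(T_f)+B_k+o(1),\qquad B_k=T_{q\circ\psi\circ u_k}.
\end{equation}
Here $B_k\to0$ $*$-strongly and $\|B_k\|\le\max_\Sigma|q|$. Therefore
\begin{equation}\label{eq:normbound}
\limsup_k\|q(T_{f_k})\|\le\max\Big\{\|q(T_f)\|,\ \max_\Sigma|q|\Big\},
\end{equation}
which proves (A2).

Suppose that, along a subsequence, points $\lambda_k\in\sigma(T_{f_k})\setminus\Omega$ converge to $\lambda$. Then $\lambda\notin\Omega$, and in particular $\lambda\ne0$. The right side of \eqref{eq:normbound} bounds $|q(\lambda)|$. Apply this to $q(t)=t\,q_1(t)^N$, where $q_1$ is an arbitrary polynomial, take $N$th roots, and let $N\to\infty$. This gives $|q_1(\lambda)|\le\max_{\sigma(T_f)\cup\Sigma}|q_1|$. Thus $\lambda$ lies in the polynomial hull of a compact subset of $\Omega$, a contradiction. This proves (A1).

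For (A3), fix a link with vectors $a,b$, and let $v_k,w_k$ have norm at most $2$. After passing to a subsequence, they converge weakly to $v,w$, and $\|v_k-v\|\to s$ and $\|w_k-w\|\to t$. For each polynomial $q$ of the link, $q(T_f)$ is compact, $\|B_k\|\le1$, and
\[
\langle B_kv_k,w_k\rangle=\langle B_k(v_k-v),w_k-w\rangle+o(1).
\]
By \eqref{eq:split},
\[
\liminf_k\Re\langle q(T_{f_k})v_k,w_k\rangle\ge\Re\langle q(T_f)v,w\rangle-st.
\]
On the other hand,
\[
\|v_k-a\|^2+\|w_k-b\|^2\to\|v-a\|^2+\|w-b\|^2+s^2+t^2.
\]
Since $s^2+t^2\ge st$, the limit inferior of the quantity in (A3) for $f_k$ is at least its value for $f$.
\end{proof}

\subsection{Doubling the symbol}

\begin{proposition}\label{prop:double}
Let $f$ be admissible, let $\cU$ be a neighborhood of $f$, and let $a,b$ be unit vectors. There are integers $n,m$, a banded symbol $f'\in\cU$ admissible for a refinement of the scheme, and subspaces $X,Y\subset G_m$ such that
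\begin{equation}\label{eq:XY}
T_{f'}X\subset X,\qquad T_{f'}^*Y\subset Y,\qquad X\perp Y,\qquad
\|P_Xb\|>\tfrac12,\qquad \|P_Ya\|>\tfrac12 .
\end{equation}
Moreover, all eigenvalues of $T_{f'}|_X$ and of $T_{f'}^*|_Y$ are algebraically simple.
\end{proposition}

\begin{proof}
We may take $\cU$ open. In Lemma~\ref{lem:exhaust} we have $q(T_{f_i})E_i\to q(T_f)$ in norm whenever $q(0)=0$, because $q(T_f)$ is compact. After a small perturbation we may therefore assume that $T=T_f$ has a Riesz projection $E$, for a finite set $\Lambda$ of nonzero eigenvalues, such that
\begin{equation}\label{eq:E}
\|Eb-b\|<\tfrac1{10},\qquad\|E^*a-a\|<\tfrac1{10},
\end{equation}
and such that the sets $\mathcal A_j=\{q(T)E:q\in\cQ_j\}$ satisfy
\begin{equation}\label{eq:Aj}
\max_{A\in\mathcal A_j}\|A\|<M_j,\qquad R(\mathcal A_j;a_j,b_j)>\tfrac15 .
\end{equation}

\emph{Step 1: the reflected copy.} Let $\eta_k$ leave every compact subset of $\cD$, and put
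\[
U_k=U_{\eta_k},\qquad Q_k^\pm=\tfrac12(I\pm U_k),\qquad f_k=f+f\circ\varphi_{\eta_k},\qquad S_k=T_{f_k}=T+T_k',
\]
where $T_k'=U_kTU_k$. The orthogonal projections $Q_k^\pm$ commute with $S_k$. For every compact $A$ we have $U_kAU_k\to0$ $*$-strongly, so $TT_k'$ and $T_k'T$ tend to $0$ in norm. From
\[
(\lambda-T_k')(\lambda-T)=\lambda(\lambda-S_k)+T_k'T
\]
we see that $\sigma(S_k)$ eventually lies in any given neighborhood of $\sigma(T)$. We also obtain, uniformly on compact subsets of $\C\setminus\sigma(T)$,
\[
(\lambda-S_k)^{-1}=\lambda(\lambda-T)^{-1}(\lambda-T_k')^{-1}+o(1)
=(\lambda-T)^{-1}+(\lambda-T_k')^{-1}-\lambda^{-1}+o(1).
\]
Consequently, for each fixed $\phi$ holomorphic near $\sigma(T)$ with $\phi(0)=0$,
\begin{equation}\label{eq:double}
\phi(S_k)=\phi(T)+U_k\phi(T)U_k+o(1).
\end{equation}

Let $\Delta$ be a union of small disjoint closed discs centered at the points of $\Lambda$ and containing no other point of $\sigma(T)$. Use the symmetric case of Lemma~\ref{lem:riesz} to change $f_k$ by less than $1/k$ in $\|\cdot\|_*$, so that $S_k$ still commutes with $U_k$ and all its eigenvalues in $\Delta$ are algebraically simple. The preceding limits are unaffected. The two copies of $f$ have disjoint supports for large $k$. Hence, by \eqref{eq:orth} and \eqref{eq:double}, $f_k$ eventually belongs to $\cU$ and satisfies (A1) and (A2).

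Each eigenvector of $S_k$ with eigenvalue in $\Delta$ lies in $\ran Q_k^+$ or in $\ran Q_k^-$. This divides these eigenvalues into two disjoint sets $\Lambda_k^\pm$. If $F_k$ is the Riesz projection of $S_k$ for $\Delta$, then the Riesz projection for $\Lambda_k^\pm$ is $F_k^\pm=Q_k^\pm F_k$.

\emph{Step 2: restoring the links.} Fix $j$. For $q_+,q_-\in\cQ_j$ let $\phi_k$ equal $q_\pm$ near $\Lambda_k^\pm$ and $0$ near the rest of $\sigma(S_k)$. Let $\Phi_{j,k}$ be the set of these functions. They vanish at $0$, and they have modulus less than $1$ on $\sigma(S_k)\subset\Omega$. Put $A_\pm=q_\pm(T)E$. Applying \eqref{eq:double} to the function equal to $q_\pm$ near $\Delta$ and to $0$ near the rest of $\sigma(T)$ gives
\begin{equation}\label{eq:independent}
\phi_k(S_k)=\sum_\pm Q_k^\pm(A_\pm+U_kA_\pm U_k)+o(1)
=2\sum_\pm Q_k^\pm A_\pm Q_k^\pm+o(1).
\end{equation}
The first sum is an orthogonal direct sum. By \eqref{eq:orth} and \eqref{eq:Aj}, $\|\phi_k(S_k)\|<M_j$ for large $k$.

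Let $v_k,w_k$ have norm at most $2$. Pass to a subsequence along which $v_k,U_kv_k,w_k,U_kw_k$ converge weakly to $v,v',w,w'$. Since $A_\pm$ are compact, \eqref{eq:independent} yields
\[
\langle\phi_k(S_k)v_k,w_k\rangle\to\frac12\sum_\pm\langle A_\pm(v\pm v'),w\pm w'\rangle .
\]
Put $x_k=v-a_j+U_kv'$. Since $U_k\to0$ weakly, both $\|x_k\|^2$ and $\langle v_k-a_j,x_k\rangle$ tend to $\|v-a_j\|^2+\|v'\|^2$. The Cauchy--Schwarz inequality and the parallelogram law give
\[
\liminf_k\|v_k-a_j\|^2\ge\|v-a_j\|^2+\|v'\|^2=\frac12\sum_\pm\|v\pm v'-a_j\|^2 ,
\]
and the same holds for $w_k$ and $b_j$. The operators $A_+$ and $A_-$ range independently over $\mathcal A_j$. Using \eqref{eq:R} at the two pairs $(v\pm v',w\pm w')$ and averaging, we obtain
\[
\liminf_kR\big(\{\phi(S_k):\phi\in\Phi_{j,k}\};a_j,b_j\big)\ge R(\mathcal A_j;a_j,b_j)>\tfrac15 .
\]
By Lemma~\ref{lem:mergelyan}, for each large $k$ the symbol $f_k$ is admissible for a refinement.

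\emph{Step 3: the subspaces.} Put $X=\ran F_k^+$ and $Y=\ran(F_k^-)^*$. They are invariant under $S_k$ and $S_k^*$, respectively, and they are orthogonal because $F_k^-F_k^+=0$. By \eqref{eq:double},
\[
F_k^+b=Q_k^+Eb+o(1),\qquad (F_k^-)^*a=Q_k^-E^*a+o(1).
\]
Since $\|Q_k^-b\|$ and $\|Q_k^+a\|$ tend to $1/\sqrt2$, and $1/\sqrt2+1/10<\sqrt3/2$, it follows from \eqref{eq:E} that $\dist(b,X)$ and $\dist(a,Y)$ are less than $\sqrt3/2$ for large $k$. These are the inequalities in \eqref{eq:XY}. Fix such a $k$ and the corresponding refinement.

Finally, apply Lemma~\ref{lem:cut} to $f_k$, with $\eps$ small and $N$ large, to obtain an admissible $f'\in\cU$. Redefine $X$ and $Y$ by the Riesz projections of $T_{f'}$ for the eigenvalues near $\Lambda_k^\pm$. Simplicity and \eqref{eq:XY} persist. Since
\[
\|T_{f'}(I-P_m)\|\le\eps+\|S_k(I-P_m)\|
\]
is arbitrarily small, these eigenvalues lie outside the spectrum of $T_{f'}$ on the reducing subspace $G_m^\perp$. Hence $X,Y\subset G_m$.
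\end{proof}

\subsection{Moving eigenvalues to one point}

In this subsection the scheme and the integer $n$ are fixed.

\begin{proposition}\label{prop:move}
Let $f$ be admissible and banded. Let $X,Y\subset G_{m_0}$ be orthogonal subspaces with $T_fX\subset X$ and $T_f^*Y\subset Y$, and suppose that all eigenvalues of $T_f|_X$ are algebraically simple. Let $p\in\Omega$, let $\eps>0$, and let $\cU$ be a neighborhood of $f$. Then there are an admissible banded symbol $f'\in\cU$ and a subspace $X'\perp Y$, contained in some $G_{m'}$, such that
\begin{enumerate}
\item[(i)] $T_{f'}^*=T_f^*$ on $Y$;
\item[(ii)] $X'$ is invariant under $T_{f'}$, and $T_{f'}-p$ is nilpotent on $X'$;
\item[(iii)] $\dist(x,X')\le\eps\|x\|$ for all $x\in X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda=\sigma(T_f|_X)\cup\{p\}\subset\Omega$, and let $\Psi:\D\to\Omega$ be a conformal map with $\Psi(0)=p$. Choose $r'<r<1$ so that $O=\Psi(r'\D)$ contains $\Lambda\cup\{0\}$. Let $\psi$ be a Taylor polynomial of $t\mapsto\Psi(rt)$ of high degree. Then $\psi(0)=p$ and $\psi(\overline\D)\subset\Omega$. By Rouch\'e's theorem, for every $\lambda\in O$ the polynomial $\psi-\lambda$ has exactly one zero in $\D$ and none on $\partial\D$. Let $c\in\D$ be the zero of $\psi$, and take $\delta$ from Lemma~\ref{lem:slow}. We shall use four corrections $g_1,\dots,g_4\in\cC$, each with $\|g_i\|_*<\delta/4$.

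\emph{Step 1: creating an index.} Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
u(z)=\bar\zeta+\chi\big(\beta(0,z_1)/t\big)(c-\bar\zeta),
\]
with $u=c$ when $z_1=0$. On $\cD_1$ the differential of $\zeta$ has norm $(1-|z_1|^2)/|z_1|$ for the disc and $1/|z_1|$ for the plane. Hence $u$ is $\delta$-slow for large $t$. The symbol $\psi\circ u$ depends only on $z_1$ and is a trigonometric polynomial in $\arg z_1$, so it is $(\deg\psi)$-banded. It tends to $0$ boundedly and pointwise as $t\to\infty$. Fix $t$ so large that, in addition, the symbol $g_1=-\Gamma(\psi\circ u)$ from Lemma~\ref{lem:entries}(a) has $\|g_1\|_*<\delta/4$.

The operator $S=T_{f+\psi\circ u+g_1}$ satisfies $S=T_f$ and $S^*=T_f^*$ on $G_{m_0}$. In particular, $H_0=G\ominus Y$ is invariant under $S$ and contains $X$. We can write
\begin{equation}\label{eq:model}
S=T_{\psi(\bar\zeta)}+T_h,
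\end{equation}
where $h$ is banded and vanishes for $|z_1|>r_0$, for some $r_0<r_\infty$. By \eqref{eq:decay}, $T_h|_G$ is Hilbert--Schmidt.

Let $V$ be the isometry of $G$ that raises the power of $z_1$ by one in the basis of normalized monomials. It is a shift of finite multiplicity $\kappa=\dim G_0$. By \eqref{eq:entry}, $T_{\bar\zeta^l}$ lowers the power of $z_1$ by $l$, with weights
\[
\frac{\int r^{2j-l}\rho_{\mu\mu}\,dr}
{\big(\int r^{2j}\rho_{\mu\mu}\,dr\int r^{2j-2l}\rho_{\mu\mu}\,dr\big)^{1/2}}\qquad(j\ge l).
\]
These are quotients of beta or gamma integrals, and they tend to $1$ as $j\to\infty$. Thus $S|_G-\psi(V^*)$ is compact. Factoring $\psi-\lambda$ shows that $S|_G-\lambda$ is Fredholm of index $\kappa$ for every $\lambda\in O$. Since $Y$ is finite-dimensional, the same is true of $S|_{H_0}-\lambda$.

\emph{Step 2: removing the cokernels.} Let $\mathcal G$ be the vector space of banded $g\in\cC$ with $T_gX=0$ and $T_g^*Y=0$. Among those with $\|g\|_*<\delta/4$, choose $g_2$ so that $A=(S+T_{g_2})|_{H_0}$ minimizes
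\[
\sum_{\lambda\in\Lambda}\dim\ker(A-\lambda)^* .
\]
We claim that the minimum is zero.

Suppose that $0\ne y\in\ker(A-\lambda)^*$ for some $\lambda\in\Lambda$. Then $\dim\ker(A-\lambda)\ge\kappa+1\ge2$. The eigenvalues of $A|_X=T_f|_X$ are simple, so there is $x\in\ker(A-\lambda)$ with $x\notin X$. For large $m\ge m_0$ the operator
\[
F=\langle\,\cdot\,,P_mx-P_Xx\rangle\,P_my
\]
satisfies $F=P_mFP_m$, $FX=0$, $F^*Y=0$ and $\langle Fx,y\rangle\ne0$. Lemma~\ref{lem:entries}(c) gives $g\in\mathcal G$ with $\langle T_gx,y\rangle\ne0$.

Write $A-\lambda+sT_g|_{H_0}$ in block form relative to $\ker(A-\lambda)$ in the domain and $\ker(A-\lambda)^*$ in the target. For small $s$ the complementary block is invertible. The Schur complement is $s$ times the compression of $T_g$ between these two kernels, plus $O(s^2)$, so it is nonzero for small $s\ne0$. Hence the dimension of the cokernel at $\lambda$ decreases. By upper semicontinuity it does not increase at the other points of $\Lambda$. This contradicts minimality and proves the claim.

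Thus $A-\lambda$ is onto for $\lambda\in\Lambda$. On a connected Fredholm domain the dimension of the cokernel is constant, except on a discrete set where it is larger \cite[Section IV.5]{Kato}. Therefore the set $O'$ of $\lambda\in O$ for which $A-\lambda$ is onto is open and connected. For $\lambda\in O'$ put
\[
\mathcal R(\lambda)=\bigcap_N\ran(A^*-\bar\lambda)^N=\Big(\bigcup_N\ker(A-\lambda)^N\Big)^\perp,
\]
the complement being taken in $H_0$. The operator $A^*-\bar\lambda$ is bounded below, say by $c_\lambda>0$, and maps $\mathcal R(\lambda)$ onto itself. If $|\lambda'-\lambda|<c_\lambda$, a Neumann series shows that $A^*-\bar\lambda'$ also maps $\mathcal R(\lambda)$ onto itself, so $\mathcal R(\lambda)\subset\mathcal R(\lambda')$. If $|\lambda'-\lambda|<c_\lambda/2$, the roles of the two points can be exchanged. Hence $\mathcal R$ is constant on $O'$.

The space $X$ is spanned by eigenvectors of $A$ with eigenvalues in $\Lambda$, so it is orthogonal to $\mathcal R(p)$. We can therefore fix $N$ such that
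\begin{equation}\label{eq:absorb}
\dist\big(x,\ker(A-p)^N\big)\le\frac\eps2\|x\|\qquad(x\in X).
\end{equation}

\emph{Step 3: making the kernel consist of polynomials.} Choose $B$ so that $h+g_2$ is $B$-banded. Apply Lemma~\ref{lem:entries}(b) to this symbol with $L=N+2B$, and call the resulting symbols $g^{(m)}$. Put
\[
S_m=T_{\psi(\bar\zeta)}+T_{h+g_2-g^{(m)}},\qquad A_m=S_m|_{H_0}.
\]
Then $S_m^*=T_f^*$ on $Y$, so $A_m$ acts on $H_0$, and $A_m\to A$ in norm. We claim that
\[
(S_m-p)G_i\subset G_{i-1}\qquad(m+B<i\le m+B+N).
\]
The operator $T_{\psi(\bar\zeta)}-p$ strictly lowers the degree in $z_1$, because $\psi(0)=p$. An entry of $h+g_2-g^{(m)}$ with $j\le i\le k$ either has $k-j>B$ or has $m\le j,k\le m+L$, and it vanishes in both cases. This proves the claim.

With $m'=m+B+N$ and $m\ge m_0$, it follows that $(A_m-p)^N$ maps $G_{m'}\ominus Y$ into $G_{m+B}\ominus Y$. Its kernel in $G_{m'}\ominus Y$ therefore has dimension at least $\kappa N$. For large $m$ the operator $(A_m-p)^N$ is onto and has index $\kappa N$, so this is its whole kernel:
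\[
X':=\ker(A_m-p)^N\subset G_{m'}\ominus Y.
\]
The projection onto the kernel of a surjective operator $C$ is $I-C^*(CC^*)^{-1}C$, which depends continuously on $C$. By \eqref{eq:absorb}, we can fix $m$ so large that (iii) holds and $g_3=-g^{(m)}$ has $\|g_3\|_*<\delta/4$.

\emph{Step 4: returning to compact support.} Put
\[
u_k=c+\chi\big(\beta(0,z)/k\big)(u-c),\qquad h_k=\psi\circ u-\psi\circ u_k.
\]
Then $u_k-c$ has compact support, and $u_k$ is $\delta$-slow for large $k$. The symbols $h_k$ are invariant under rotations of $z'$, are $(\deg\psi)$-banded, and tend to $0$ boundedly and pointwise. Let $\Gamma'$ be the map in Lemma~\ref{lem:entries}(a) for $G_{m'}$. For large $k$ the symbol $g_4=\Gamma'h_k$ has $\|g_4\|_*<\delta/4$. Set
\[
f'=f+\psi\circ u_k+g_1+g_2+g_3+g_4.
\]
This symbol is banded, and by Lemma~\ref{lem:slow} it is admissible and belongs to $\cU$. By \eqref{eq:model},
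\[
S_m-T_{f'}=T_{h_k-\Gamma'h_k},
\]
and this operator and its adjoint vanish on $G_{m'}\supset X'+Y$. This gives (i) and (ii).
\end{proof}

\subsection{Adding a link and passing to the limit}

\begin{proposition}\label{prop:link}
Let $f$ be admissible, let $\cU$ be a neighborhood of $f$, and let $a,b$ be unit vectors. Then some symbol in $\cU$ is admissible for a refinement with one additional link, whose vectors are $a,b$.
\end{proposition}

\begin{proof}
We may take $\cU$ open. Apply Proposition~\ref{prop:double}, and choose $p\ne0$ in the domain $\Omega$ of the resulting scheme. Apply Proposition~\ref{prop:move} with small $\eps$, and replace $X$ by $X'$. The restriction of the adjoint to $Y$ has not changed. We may therefore apply Proposition~\ref{prop:move} once more, to the conjugate symbol and the adjoint scheme, with $\bar p$ in place of $p$ and with the two subspaces exchanged. By part (i), this does not change the operator on $X$. By part (iii), the inequalities in \eqref{eq:XY} persist.

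After renaming, we have an admissible $f\in\cU$ and finite-dimensional subspaces $X\perp Y$, invariant under $T=T_f$ and $T^*$, respectively, such that
\[
(T-p)|_X\text{ and }(T^*-\bar p)|_Y\text{ are nilpotent},\qquad
\|P_Xb\|>\tfrac12,\qquad\|P_Ya\|>\tfrac12 .
\]
Let $E$ be the Riesz projection of $T$ at $p$, and let $\mathcal E=\ran E$. Then $X\subset\mathcal E\cap Y^\perp$ and $Y\subset\ran E^*$. Refine the chain of invariant subspaces $\{0\}\subset\mathcal E\cap Y^\perp\subset\mathcal E$ to a complete one. This gives a basis $e_1,\dots,e_l$ of $\mathcal E$ in which $T-p$ is strictly upper triangular and
\[
\mathcal E\cap Y^\perp=\operatorname{span}\{e_1,\dots,e_j\}
\]
for some $j$. Define $Je_i=e_{i-1}$ and $Je_1=0$. For small $s\ne0$, the strictly upper triangular operator $N=(T-p)|_{\mathcal E}+sJ$ has no zero entry just above the diagonal. Consequently,
\begin{equation}\label{eq:generate}
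\operatorname{span}\{Nx,N^2x,\dots,N^lx\}\supset\mathcal E\cap Y^\perp\supset X
\qquad\text{for every }x\in\mathcal E\setminus Y^\perp .
\end{equation}

Apply Lemma~\ref{lem:riesz} with $Z=p+N$. For small $s$ the symbol $f'=f+g$ is admissible and belongs to $\cU$, and $W$ is so close to $I$ that
\[
P_YW^{-1}v\ne0,\qquad P_XW^*w\ne0
\qquad\text{whenever }\|v-a\|\le\tfrac12,\ \ \|w-b\|\le\tfrac12 .
\]
For $1\le k\le l$ let $\phi_k(\lambda)$ equal $(\lambda-p)^k$ near $p$ and $0$ near the rest of $\sigma(T_{f'})$. These functions vanish on $\sigma(T_{f'})$, and
\[
\langle\phi_k(T_{f'})v,w\rangle=\langle N^kEW^{-1}v,W^*w\rangle .
\]
Since $E^*$ fixes $Y$, we have $P_YEW^{-1}v=P_YW^{-1}v\ne0$. By \eqref{eq:generate}, for every pair $v,w$ in the two balls at least one of these inner products is nonzero. The balls are weakly compact and the operators $\phi_k(T_{f'})$ have finite rank. Hence there is $\delta>0$ such that
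\[
\max_k|\langle\phi_k(T_{f'})v,w\rangle|\ge\delta
\qquad\big(\|v-a\|\le\tfrac12,\ \ \|w-b\|\le\tfrac12\big).
\]

Let $\Phi$ consist of $0$ and the functions $\pm2\phi_k/\delta$ and $\pm2i\phi_k/\delta$. For $\mathcal A=\{\phi(T_{f'}):\phi\in\Phi\}$, the expression under the infimum in \eqref{eq:R} is at least $1$ when $v,w$ lie in the two balls, and at least $1/4$ otherwise. Thus $R(\mathcal A;a,b)\ge1/4$. Choose $M\ge1$ larger than the norms of all operators in $\mathcal A$. Lemma~\ref{lem:mergelyan}, applied with the old sets $\cQ_j$ and with $\Phi$ for the new triple $(a,b,M)$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(a_j,b_j)_{j\ge1}$ be dense in the set of pairs of unit vectors, and let $\Pi_i$ be the orthogonal projection onto the polynomials of degree at most $i$. The symbol $f_0$ is admissible for the scheme with no links and only the compulsory pair in $\cB$. Let $\cU_0$ be any closed neighborhood of $f_0$ in $\mathcal X$.

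For $i\ge1$, Proposition~\ref{prop:link} gives a symbol $f_i$ in the interior of $\cU_{i-1}$ that is admissible for a refinement of the preceding scheme, with links
\[
(a_j,b_j,M_j,\cQ_j^{(i)}),\qquad 1\le j\le i.
\]
The number $M_j$ does not depend on $i$. For each polynomial $q$, the map $h\mapsto q(T_h)$ is strongly continuous on $\mathcal X$. We can therefore choose a closed neighborhood $\cU_i\subset\cU_{i-1}$ of $f_i$, of diameter at most $1/i$, such that
\begin{equation}\label{eq:freeze}
\big\|\big(q(T_h)-q(T_{f_i})\big)\Pi_i\big\|\le\frac1i
\qquad\big(h\in\cU_i,\ \ q\in\cQ_j^{(i)},\ \ j\le i\big).
\end{equation}

The symbols $f_i$ converge locally uniformly to some $f\in\bigcap_i\cU_i$, with $\|f\|_\infty\le1$ and $\Lip(f)\le L_0$. A pair that enters $\cB$ remains there at all later stages. By (A2) and strong convergence,
\begin{equation}\label{eq:finalbound}
\|q(T_f)\|\le M_j\qquad\big(q\in\cQ_j^{(i)},\ \ i\ge j\big).
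\end{equation}

Suppose that $T_f$ has a closed invariant subspace $\mathcal M$ different from $\{0\}$ and $H$. Take unit vectors $v\in\mathcal M$ and $w\perp\mathcal M$, and fix $j$ with
\[
\|v-a_j\|^2+\|w-b_j\|^2<\frac1{10}.
\]
For large $i$ the same inequality holds with $\Pi_iv$ in place of $v$. By (A3) there is $q_i\in\cQ_j^{(i)}$ with $\Re\langle q_i(T_{f_i})\Pi_iv,w\rangle>1/10$. Now \eqref{eq:freeze} and \eqref{eq:finalbound} give
\[
0=\Re\langle q_i(T_f)v,w\rangle\ge\frac1{10}-\frac1i-M_j\|v-\Pi_iv\|.
\]
The right side is positive for large $i$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:dense}
On $A^2(\mathbb B_d)$ and on $F^2(\C^d)$, every $T_g$ with $\|g\|_\infty\le1$ is a $*$-strong limit of Toeplitz operators $T_{f_k}$, with $\|f_k\|_\infty\le1$, that have no nontrivial closed invariant subspace.
\end{corollary}

\begin{proof}
Choose $g_k\in C_c^1(\cD)$ with $\|g_k\|_\infty<1$ and $g_k\to g$ almost everywhere. Theorem~\ref{thm:main} gives $f_k$ with $|f_k-g_k|<1/k$ on $\{\beta(0,z)\le k\}$. Then $f_k\to g$ boundedly and almost everywhere.
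\end{proof}

\begin{corollary}\label{cor:pdo}
For every $d\ge1$ there is a smooth function on $\mathbb R^{2d}$, bounded together with each of its derivatives, whose Weyl quantization has no nontrivial closed invariant subspace in $L^2(\mathbb R^d)$.
\end{corollary}

\begin{proof}
The Bargmann transform makes $T_f$ on $F^2(\C^d)$ unitarily equivalent to a Weyl operator. Up to a linear change of variables, its symbol is the convolution of $f$ with a Gaussian \cite[Section 2.7]{Folland}. For the bounded function $f$ of Theorem~\ref{thm:main}, every derivative of this convolution is bounded.
\end{proof}

\begin{remark}
Replacing $f$ by $1+\eps f$ does not change the invariant subspaces. Hence, for every $\eps>0$, there is a counterexample whose Berezin transform $\widetilde f(z)=\langle T_fk_z,k_z\rangle$ stays within $\eps$ of $1$ on all of $\cD$. If the Berezin transform actually tends to $1$, then $T_f-I$ is compact and invariant subspaces exist. Thus, as for essential positivity \cite{PV,Looi}, a conclusion that follows from a limit of the Berezin transform does not follow from bounds on it.
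\end{remark}

\begin{remark}
The construction repeats the whole symbol at every stage, and it does not produce a symbol continuous on the closed ball. It also depends on the existence of nonzero compact Toeplitz operators, of which the Hardy space has none. We do not settle the invariant subspace problem in either of those two classes.
\end{remark}

\end{document}
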